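\documentclass[12pt, reqno]{amsart}

\usepackage[a4paper, centering, total={170mm,240mm}]{geometry}
\usepackage{amssymb}
\usepackage{palatino}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=purple, urlcolor=blue]{hyperref}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\SL{\operatorname{SL}}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{rmk}[prop]{\it Remark}

\begin{document}

\title[Amalgams without the Approximation Property]{{\bf\Large Amalgamated free products without the Approximation Property and weak*-continuity of means}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Approximation Property of Haagerup and Kraus is not stable under amalgamated free products. Our main example is a finitely generated amalgam of two locally finite groups over an abelian subgroup, and none of its non-trivial quotients has the Approximation Property. The obstruction is the convolution of the invariant means of the two factors. It is weak*-continuous on the space of Herz--Schur multipliers, although neither of the two means is. As a consequence, a reduced amalgamated free product of AF algebras may fail the operator approximation property. We also give examples whose factors are finitely generated amenable groups, or free groups of rank 2.
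\end{abstract}

\begingroup
\def\uppercasenonmath#1{}
\let\MakeUppercase\relax
\maketitle
\endgroup

\section{{\bf Introduction}}

The Approximation Property (AP) was defined by Haagerup and Kraus \cite{HaaKra} as a weakening of weak amenability with much better permanence properties. For a discrete group, it is equivalent to the operator approximation property of the reduced C${}^*$-algebra, and it implies exactness. It is also the precise condition under which Fourier series in crossed products can be summed \cite{CraNeu}. Introductions to the subject can be found in \cite[\S 12.4]{BroOza} and \cite[\S 10]{Ver2}.

Let $G$ be a discrete group. A function $\varphi:G\to\C$ is a \textit{Herz--Schur multiplier} if there are bounded maps $\xi,\eta$ from $G$ to a Hilbert space such that
\begin{align}\label{HS}
\varphi(st)=\langle\xi(t),\eta(s)\rangle,\quad\forall s,t\in G.
\end{align}
These functions form a Banach space $M_0A(G)$, normed by the infimum of $\|\xi\|_\infty\|\eta\|_\infty$. This space has a natural predual $Q(G)$. The group $G$ has \textit{AP} if the constant function $1$ lies in the weak*-closure of the finitely supported functions.

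The class of groups with AP is closed under subgroups, increasing unions and extensions; see \cite{HaaKra}. It follows that an amalgam $A\ast_C B$ has AP as soon as it admits a homomorphism to a group with AP that is injective on $A$ and on $B$, because the kernel is then free. This covers free products and doubles of groups with AP. Moreover, amalgams of amenable groups over finite subgroups are weakly amenable \cite{BozPic}.

For general amalgams, the behaviour of the neighbouring properties is well understood. Exactness is always preserved \cite{Dyk}. Weak amenability, the Haagerup property and the weak Haagerup property are not, since $\Z^2\rtimes\SL_2(\Z)$ is an amalgam of amenable groups that satisfies none of them; see \cite{HaaKnu}. That group, however, has AP. To the best of our knowledge, the question of whether AP passes to amalgamated free products has remained open, even for amenable factors. In this paper, we answer it in the negative.

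The first exact groups without AP were found by Lafforgue and de la Salle \cite{LafdlS} among higher rank lattices; see also \cite{HaadL} and, for groups acting on $\tilde{A}_2$-buildings, \cite{LedlSWi}. Haagerup, Knudby and de Laat \cite{HaKndL} isolated the underlying obstruction, called Property (T${}^*$): the unique invariant mean on $M_0A(G)$ is weak*-continuous. Vergara \cite{Ver} developed this point of view for coefficients of uniformly bounded representations. He showed that the invariant mean is weak*-continuous exactly when there is a Kazhdan projection, and that both are then the same norm limit of probability measures. All these conditions imply Property (T), so a non-trivial amalgam never satisfies them. In our main example, a similar correspondence between means and projections holds for a \textit{product of two} of them.

More precisely, let $A$ and $B$ be subgroups of $G$, and let $m_A$ and $m_B$ be the unique invariant means on $M_0A(A)$ and $M_0A(B)$. We define a mean on $M_0A(G)$ by
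\begin{align*}
(m_A\ast m_B)(\varphi)=m_A\big(a\mapsto m_B(b\mapsto\varphi(ab))\big).
\end{align*}
If $A$ is infinite and amenable, then $m_A$ itself is not weak*-continuous. Consider now the two locally finite fields
\begin{align*}
F_0=\bigcup_{k\geq 0}\F_{2^{2\cdot 2^k}},\qquad F_1=\bigcup_{k\geq 0}\F_{2^{3\cdot 2^k}}.
\end{align*}
The groups $\SL_2(F_0)$ and $\SL_2(F_1)$ are locally finite and simple. In each of them, the upper unitriangular matrices form a copy of $C=\bigoplus_{\N}\Z/2\Z$. Our main result is the following.

\begin{thm}\label{Thm_main}
Let $A=\SL_2(F_0)$ and $B=\SL_2(F_1)$. Their upper unitriangular subgroups can be identified with $C$ in such a way that $G=A\ast_C B$ satisfies the following:
\begin{itemize}
\item[a)] It is generated by the finite groups $\SL_2(\F_4)\leq A$ and $\SL_2(\F_8)\leq B$.
\item[b)] The mean $m_A\ast m_B$ is $\sigma(M_0A(G),Q(G))$-continuous.
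\item[c)] If a discrete group $\Lambda$ admits a non-trivial homomorphism $G\to\Lambda$, then $\Lambda$ has neither AP nor the weak Haagerup property.
\end{itemize}
In particular, $G$ does not have AP.
\end{thm}

Thus AP can fail for a group acting on a tree with locally finite stabilisers. Such a group is exact \cite{Dyk} and K-amenable \cite{Pim}. By (c), AP also fails for an HNN extension of the locally finite group $A\times B$, namely the one that conjugates $C\times\{e\}$ to $\{e\}\times C$.

The corresponding permanence questions for operator algebras have negative answers too.

\begin{cor}\label{Cor_OA}
The following hold:
\begin{itemize}
\item[(i)] There is a reduced amalgamated free product of two unital AF algebras over a commutative subalgebra that does not have the operator approximation property.
\item[(ii)] There is a tracial amalgamated free product of two copies of the hyperfinite $\mathrm{II}_1$ factor over a maximal abelian subalgebra that does not have the weak* operator approximation property.
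\end{itemize}
\end{cor}

In uniformly bounded representations, the mean of Theorem \ref{Thm_main} acts as a product of two projections. As in \cite{Ver}, for $c\geq 1$, we write $\tilde{A}_c(G)$ for the completion of $\ell^1(G)$ under the norm $\sup_\pi\|\pi(f)\|$, where $\pi$ runs over the Hilbert space representations with $\sup_s\|\pi(s)\|\leq c$.

\begin{cor}\label{Cor_ub}
Let $G$ be as in Theorem \ref{Thm_main} and $c\geq 1$. There is $\omega\in\tilde{A}_c(G)$ such that, for every representation $\pi$ bounded by $c$,
\begin{align*}
\pi(\omega)=P_AP_B,
\end{align*}
where $P_A$ and $P_B$ are the projections onto the $A$-invariant and the $B$-invariant vectors obtained by averaging. In particular, if $\pi$ almost has invariant vectors, then it has a non-zero $A$-invariant vector.
\end{cor}

The factors in Theorem \ref{Thm_main} have torsion and are not finitely generated. Neither of these features is necessary.

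\begin{thm}\label{Thm_fg}
There are amalgams $A\ast_C B$ without AP of each of the following kinds:
\begin{itemize}
\item[a)] The groups $A$ and $B$ are finitely generated and amenable, and $C$ is finitely generated and solvable.
\item[b)] The groups $A$ and $B$ are free of rank 2.
\end{itemize}
\end{thm}

In Theorem \ref{Thm_main}, the finite subgroups of $A$ and those of $B$ cut out two filtrations of $C$, which drift further and further apart. Our last result says that some drift of this kind is needed.

\begin{thm}\label{Thm_pos}
Let $A$ and $B$ be countable, locally finite groups with a common subgroup $C$. Assume that there is $r\geq 1$ with the following property. Any two finite subsets of $A$ and $B$ are contained, respectively, in finite subgroups $K\leq A$ and $K'\leq B$ such that $K\cap K'$ has index at most $r$ in both $K\cap C$ and $K'\cap C$. Then $A\ast_C B$ has AP.
\end{thm}

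Several ingredients of the proofs are borrowed. Building a Cauchy sequence of averages, each step of which is estimated inside a compact subgroup, is Lafforgue's method \cite{Laf}, as used in \cite{LafdlS}. Small angles between finite subgroups were used to prove Property (T) in \cite{DymJan,ErsJai}, and Oppenheim \cite{Opp} combined such estimates with Lafforgue's method. We bound the angles with the multiplicity argument of Sarnak and Xue \cite{SarXue}. The way in which two factors generate each other through a growing edge group is reminiscent of Dunwoody's inaccessible group \cite{Dun}. What is new here is the observation that the whole Cauchy sequence can be made to live on words of length two in an amalgam.

\subsection*{Organisation of the paper}
Section \ref{Sec_means} contains the estimates on $Q(G)$ and a criterion for $m_A\ast m_B$ to be weak*-continuous. In Section \ref{Sec_SL2}, we bound an angle in $\SL_2$ of a finite field. Theorem \ref{Thm_main} and its corollaries are proved in Section \ref{Sec_main}, and Theorem \ref{Thm_fg} in Section \ref{Sec_fg}. Section \ref{Sec_pos} deals with Theorem \ref{Thm_pos}. We close with some questions in Section \ref{Sec_ques}.

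\section{{\bf Herz--Schur multipliers and weak*-continuous means}}\label{Sec_means}

Throughout this section, $G$ is a discrete group. We write convolution in $\ell^1(G)$ by juxtaposition. For a finite subgroup $K$, we let $p_K\in\ell^1(G)$ be the uniform probability measure on $K$. For $f\in\C[K]$, we let $\|f\|_{C^*(K)}$ be the norm of $f$ in the regular representation of $K$, which is the maximum of its norms in the irreducible unitary representations.

\subsection{The predual $Q(G)$}
For $\varphi\in M_0A(G)$ and $f\in\ell^1(G)$, set $\varphi(f)=\sum_s f(s)\varphi(s)$. The space $Q(G)$ is the completion of $\ell^1(G)$ for the norm
\begin{align*}
\|f\|_Q=\sup\left\{|\varphi(f)|\ :\ \|\varphi\|_{M_0A(G)}\leq 1\right\},
\end{align*}
and $Q(G)^*=M_0A(G)$; see \cite[Proposition 1.10]{dCaHaa}. On bounded subsets of $M_0A(G)$, the weak* topology is the topology of pointwise convergence. The group $G$ has the \textit{weak Haagerup property} \cite{Knu} if $1$ is the pointwise limit of a bounded net in $M_0A(G)$ consisting of elements of $c_0(G)$.

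\begin{lem}\label{Lem_Q}
The norm of $Q(G)$ satisfies the following:
\begin{itemize}
\item[a)] For all $f,\nu,\nu'\in\ell^1(G)$, we have $\|\nu f\nu'\|_Q\leq\|\nu\|_1\|f\|_Q\|\nu'\|_1$.
\item[b)] Let $(x_i)_{i\in I}$ and $(y_j)_{j\in J}$ be finite families in $G$, and let $M$ be an $I\times J$ matrix with operator norm $\|M\|$. Then
\begin{align*}
\Big\|\sum_{i,j}M_{ij}\delta_{x_iy_j}\Big\|_Q\leq\sqrt{|I||J|}\,\|M\|.
\end{align*}
\item[c)] If $K$ is a finite subgroup and $f\in\C[K]$, then $\|f\|_Q\leq\|f\|_{C^*(K)}$.
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{HS}, left and right translations are isometries of $M_0A(G)$, which gives (a). For $\varphi$ as in \eqref{HS}, we have
\begin{align*}
\Big|\sum_{i,j}M_{ij}\langle\xi(y_j),\eta(x_i)\rangle\Big|\leq\|M\|\Big(\sum_j\|\xi(y_j)\|^2\Big)^{\frac12}\Big(\sum_i\|\eta(x_i)\|^2\Big)^{\frac12},
\end{align*}
and (b) follows. For (c), write $f=|K|^{-1}\sum_{x,y\in K}f(xy)\delta_{xy}$. Up to a permutation of its columns, $(f(xy))_{x,y}$ is the matrix of $f$ in the regular representation of $K$, so (b) applies.
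\end{proof}

The next lemma is the argument of \cite[Proposition 5.5]{HaKndL}, in which the invariance of the mean plays no role.

\begin{lem}\label{Lem_obstr}
Let $(\mu_n)$ be a sequence of probability measures on $G$ that converges in $Q(G)$ and satisfies $\|\mu_n\|_\infty\to 0$. Then $G$ has neither AP nor the weak Haagerup property.
\end{lem}
\begin{proof}
Let $\omega\in Q(G)$ be the limit. Then $\langle 1,\omega\rangle=1$. For $\varphi\in M_0A(G)$ and every finite set $S\subset G$,
\begin{align*}
|\varphi(\mu_n)|\leq\|\mu_n\|_\infty\sum_{s\in S}|\varphi(s)|+\sup_{s\notin S}|\varphi(s)|.
\end{align*}
Hence $\omega$ vanishes on $M_0A(G)\cap c_0(G)$, and $1$ is not in the weak*-closure of this space.
\end{proof}

\subsection{Interlaced chains of finite subgroups}
Recall that $M_0A(G)$ carries a unique left-invariant mean; see \cite[Proposition 3.3 and Theorem 3.6]{HaKndL}. Its unit ball is convex, translation invariant and closed under pointwise limits. Therefore $a\mapsto m_B(b\mapsto\varphi(ab))$ is again a Herz--Schur multiplier, and $m_A\ast m_B$ is well defined.

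\begin{prop}\label{Prop_chain}
Let $(K_n)_{n\geq 0}$ and $(H_n)_{n\geq 1}$ be finite subgroups of $G$ such that $|K_n|\to\infty$ and
\begin{align*}
K_n\leq K_{n+2},\qquad H_{n+1}\leq K_{n+1}\cap K_{n+2},\quad\forall n\geq 0.
\end{align*}
Assume that the numbers
\begin{align}\label{theta}
\theta_n=\|p_{K_n}p_{H_{n+1}}-p_{K_{n+2}}\|_{C^*(K_{n+2})}
\end{align}
are summable. Then there is $\omega\in Q(G)$ such that
\begin{align}\label{conv}
\|p_{K_k}p_{K_l}-\omega\|_Q\leq\sum_{n\geq\min\{k,l\}}\theta_n,
\end{align}
for all even $k$ and all odd $l$. Moreover, $\omega=m_A\ast m_B$, where $A=\bigcup_n K_{2n}$ and $B=\bigcup_n K_{2n+1}$, and $G$ has neither AP nor the weak Haagerup property.
\end{prop}
\begin{proof}
Write $p_n=p_{K_n}$. Let $k$ be even and $l$ odd. If $k<l$, then $H_{k+1}\leq K_{k+1}\leq K_l$, so $p_{H_{k+1}}p_l=p_l$ and
\begin{align*}
p_kp_l-p_{k+2}p_l=(p_kp_{H_{k+1}}-p_{k+2})p_l.
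\end{align*}
By Lemma \ref{Lem_Q}, this has norm at most $\theta_k$ in $Q(G)$. If $l<k$, then $H_{l+1}\leq K_{l+1}\leq K_k$, and
\begin{align*}
p_kp_l-p_kp_{l+2}=p_k(p_{H_{l+1}}p_l-p_{l+2}).
\end{align*}
The element in brackets is the adjoint of the one that defines $\theta_l$, so this has norm at most $\theta_l$ in $Q(G)$.

Now start from any pair $(k,l)$, and repeatedly add $2$ to the smaller entry. Each integer $n\geq\min\{k,l\}$ is raised at most once, at a cost of at most $\theta_n$. After finitely many steps, we join the sequence
\begin{align*}
p_0p_1,\quad p_2p_1,\quad p_2p_3,\quad p_4p_3,\quad\ldots
\end{align*}
This sequence is therefore Cauchy in $Q(G)$, and its limit $\omega$ satisfies \eqref{conv}. Since $\|p_kp_l\|_\infty\leq|K_l|^{-1}$, Lemma \ref{Lem_obstr} gives the last assertion.

Every weak* cluster point of $(p_{2n+1})$ in $M_0A(B)^*$ is an invariant mean. By uniqueness, this sequence converges to $m_B$. In the same way, $(p_{2n})$ converges to $m_A$. Hence, for all $\varphi\in M_0A(G)$,
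\begin{align*}
(m_A\ast m_B)(\varphi)=\lim_{k\text{ even}}\ \lim_{l\text{ odd}}\varphi(p_kp_l)=\langle\varphi,\omega\rangle,
\end{align*}
where the second equality comes from \eqref{conv}.
\end{proof}

\section{{\bf An angle in $\SL_2$ of a finite field}}\label{Sec_SL2}

For $x$ in a field, we write
\begin{align*}
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.
\end{align*}
We will use twice the following identity:
\begin{align}\label{conj}
u(x)\begin{pmatrix}a&b\\c&d\end{pmatrix}u(x)^{-1}=\begin{pmatrix}a+cx&b+(d-a)x-cx^2\\c&d-cx\end{pmatrix}.
\end{align}

\begin{lem}\label{Lem_angle}
Let $q\geq 4$ be a power of $2$, and let $V$ be an additive subgroup of $\F_{q^2}$ containing $\F_q$. Set $K=\SL_2(\F_q)$, $L=\SL_2(\F_{q^2})$ and $H=u(V)$. Then
\begin{align*}
\|p_Kp_H-p_L\|_{C^*(L)}^2\leq\frac{q}{|V|}+\left(1-\frac{q}{|V|}\right)\sqrt{\frac{2}{q}}.
\end{align*}
\end{lem}
\begin{proof}
The element $p_Kp_H-p_L$ vanishes in the trivial representation. Let $\pi$ be a non-trivial irreducible unitary representation of $L$, so that $\pi(p_L)=0$. The conjugates of $u(\F_{q^2})$ generate $L$, so the restriction of $\pi$ to $u(\F_{q^2})$ contains a non-trivial character. Since every element of $\F_{q^2}$ is a square, the diagonal subgroup permutes the non-trivial characters transitively. Thus
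\begin{align}\label{dim}
\dim\pi\geq q^2-1.
\end{align}

Let $x\in\F_{q^2}\setminus\F_q$. Suppose that an element of $K$ stays in $K$ after the conjugation \eqref{conj}. Then $c=0$, and consequently $a=d$. Since $ad=1$ and the characteristic is $2$, we get $a=d=1$. This shows that $K\cap u(x)Ku(x)^{-1}=u(\F_q)$, so the double coset $Ku(x)K$ has $|K|^2/q$ elements.

The measure $f_x=p_K\delta_{u(x)}p_K$ is uniform on this double coset. The square of its Hilbert--Schmidt norm in the regular representation of $L$ is
\begin{align*}
|L|\,\|f_x\|_2^2=\frac{q|L|}{|K|^2}=\frac{q\cdot q^2(q^4-1)}{q^2(q^2-1)^2}=\frac{q(q^2+1)}{q^2-1}.
\end{align*}
As $\pi$ occurs $\dim\pi$ times in the regular representation, \eqref{dim} yields
\begin{align*}
\|\pi(f_x)\|^2\leq\frac{q(q^2+1)}{(q^2-1)^2}\leq\frac{2}{q}.
\end{align*}
The last inequality is equivalent to $q^4-5q^2+2\geq 0$. For $x\in\F_q$, we use the trivial bound $\|\pi(f_x)\|\leq 1$. Finally,
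\begin{align*}
\|\pi(p_Kp_H)\|^2=\|\pi(p_Kp_Hp_K)\|\leq\frac{1}{|V|}\sum_{x\in V}\|\pi(f_x)\|\leq\frac{q}{|V|}+\left(1-\frac{q}{|V|}\right)\sqrt{\frac{2}{q}}.
\end{align*}
\end{proof}

\section{{\bf An amalgam of locally finite groups}}\label{Sec_main}

\subsection{The construction}
Let $(d_n)_{n\geq 0}$ be the sequence $2,3,4,6,8,12,\ldots$ given by $d_0=2$, $d_1=3$ and $d_{n+2}=2d_n$, and set $q_n=2^{d_n}$. Then
\begin{align}\label{q_n}
q_n^{4/3}\leq q_{n+1}<q_{n+2}=q_n^2,\quad\forall n\geq 0.
\end{align}
For $\epsilon\in\{0,1\}$, the field $F_\epsilon$ is the increasing union of the fields $\F_{q_n}$ with $n\equiv\epsilon\pmod 2$.

Let $C$ be the $\F_2$-vector space with basis $(e_i)_{i\geq 1}$, and let $H_n$ be the span of $e_1,\ldots,e_{d_n}$. Choose an $\F_2$-basis of $F_\epsilon$ whose first $d_n$ elements span $\F_{q_n}$, for every $n\equiv\epsilon\pmod 2$. This gives an isomorphism of additive groups $\iota_\epsilon:C\to F_\epsilon$ such that
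\begin{align*}
\iota_\epsilon(H_n)=\F_{q_n}\quad\text{whenever }n\equiv\epsilon\pmod 2.
\end{align*}
We embed $C$ in $A=\SL_2(F_0)$ by $u\circ\iota_0$, and in $B=\SL_2(F_1)$ by $u\circ\iota_1$, and we define
\begin{align*}
G=A\ast_C B.
\end{align*}
Let $K_n=\SL_2(\F_{q_n})$, viewed inside $A$ for even $n$ and inside $B$ for odd $n$.

\begin{lem}\label{Lem_chain}
The subgroups $K_n$ and $H_n$ of $G$ satisfy the hypotheses of Proposition \ref{Prop_chain}. Moreover, $\theta_n<1$ for all $n\geq 0$.
\end{lem}
\begin{proof}
Clearly $K_n\leq K_{n+2}$ and $|K_n|\to\infty$. For every $n$, the group $H_n$ is the upper unitriangular subgroup of $K_n$. Hence $H_{n+1}\leq K_{n+1}$ and $H_{n+1}\leq H_{n+2}\leq K_{n+2}$.

Let $\epsilon\equiv n\pmod 2$ and $V=\iota_\epsilon(H_{n+1})$. Then $\F_{q_n}\subset V\subset\F_{q_n^2}$ and $|V|=q_{n+1}$. Inside $K_{n+2}=\SL_2(\F_{q_n^2})$, we have $H_{n+1}=u(V)$. Since $q_n\geq 4$ and $|V|>q_n$, Lemma \ref{Lem_angle} shows that $\theta_n<1$. Together with \eqref{q_n}, it also gives
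\begin{align*}
\theta_n^2\leq q_n^{-1/3}+\sqrt{2}\,q_n^{-1/2}\leq 3q_n^{-1/3}.
\end{align*}
Since $d_n\geq n$, the sequence $(\theta_n)$ is summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_main}]
Let $M\leq K_{n+2}$ be the subgroup generated by $K_n$ and $H_{n+1}$. We have
\begin{align*}
(p_{K_n}p_{H_{n+1}}-p_{K_{n+2}})p_M=p_M-p_{K_{n+2}}.
\end{align*}
The right-hand side is a projection in $C^*(K_{n+2})$, and its norm is at most $\theta_n<1$. It is therefore zero, which means that $M=K_{n+2}$. Since $H_{n+1}\leq K_{n+1}$, the group $K_{n+2}$ lies in $\langle K_n,K_{n+1}\rangle$. By induction, $K_0$ and $K_1$ generate $G$. This proves (a). Item (b) follows from Lemma \ref{Lem_chain} and Proposition \ref{Prop_chain}.

For (c), let $\rho:G\to\Lambda$ be a homomorphism. The groups $A$ and $B$ are simple, so $\rho$ is either injective or trivial on each of them. If it is trivial on one of them, then it is trivial on $C$, and hence on the other one too. Thus a non-trivial $\rho$ is injective on every $K_n$. The numbers \eqref{theta} only depend on the finite groups $K_{n+2}$ and their subgroups, so Proposition \ref{Prop_chain} applies to the subgroups $\rho(K_n)$ and $\rho(H_n)$ of $\Lambda$.
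\end{proof}

\subsection{Operator algebras and uniformly bounded representations}
We will use the following result; see \cite[Theorem 2.1]{HaaKra} or \cite[Theorem 12.4.9]{BroOza}.

\begin{thm}[Haagerup--Kraus]\label{Thm_HK}
For a discrete group $G$, the following are equivalent:
\begin{itemize}
\item[(i)] The group $G$ has AP.
\item[(ii)] The reduced C${}^*$-algebra $C_r^*(G)$ has the operator approximation property.
\item[(iii)] The von Neumann algebra $LG$ has the weak* operator approximation property.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Corollary \ref{Cor_OA}]
With respect to the canonical conditional expectations, we have
\begin{align*}
C_r^*(G)=C_r^*(A)\ast_{C_r^*(C)}C_r^*(B),\qquad LG=LA\ast_{LC}LB;
\end{align*}
see \cite[\S 4.7]{BroOza}. By Theorems \ref{Thm_main} and \ref{Thm_HK}, these algebras fail the stated approximation properties. It remains to identify the pieces.

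Since $A$ is countable and locally finite, $C_r^*(A)$ is AF and $LA$ is hyperfinite. Since $A$ is infinite and simple, its non-trivial conjugacy classes are infinite, so $LA$ is a $\mathrm{II}_1$ factor. By \eqref{conj}, every element of $A\setminus C$ has infinitely many conjugates under $C$. Hence the abelian algebra $LC$ is maximal abelian in $LA$. The same arguments apply to $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_ub}]
Let $\pi$ be bounded by $c$. The identity
\begin{align*}
\langle\pi(st)\xi,\eta\rangle=\langle\pi(t)\xi,\pi(s)^*\eta\rangle
\end{align*}
shows that $\|\pi(f)\|\leq c^2\|f\|_Q$ for all $f\in\ell^1(G)$. By \eqref{conv}, $p_{K_{2n}}p_{K_{2n+1}}$ converges in $\tilde{A}_c(G)$. We call its limit $\omega$ too.

Since $A$ is amenable, the restriction of $\pi$ to $A$ is similar to a unitary representation, in which the $p_{K_{2n}}$ act as a decreasing sequence of orthogonal projections. Therefore $\pi(p_{K_{2n}})$ converges strongly to a projection $P_A$ onto the $A$-invariant vectors. Likewise, $\pi(p_{K_{2n+1}})$ converges strongly to $P_B$. Both sequences are bounded, so $\pi(\omega)=P_AP_B$.

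Now assume that $\pi$ almost has invariant vectors. Fix $n$ such that $\pi(p_{K_{2n}}p_{K_{2n+1}})$ is at distance less than $\frac12$ from $P_AP_B$. Take a unit vector $\xi$ that is moved by less than $\frac12$ by every element of $K_{2n}K_{2n+1}$. Then $\|P_AP_B\xi-\xi\|<1$, so $P_AP_B\xi$ is a non-zero $A$-invariant vector.
\end{proof}

\section{{\bf Finitely generated factors}}\label{Sec_fg}

\subsection{Amenable factors}
The following lemma is the embedding of B. H. Neumann and H. Neumann \cite{NeuNeu}, applied to three groups at once. We give the proof because we need the three embeddings to be compatible.

\begin{lem}\label{Lem_embed}
Let $A$ and $B$ be countable amenable groups with a common solvable subgroup $C$. There are finitely generated amenable groups $\tilde{A}$ and $\tilde{B}$, with a common finitely generated solvable subgroup $\tilde{C}$, and embeddings $A\to\tilde{A}$ and $B\to\tilde{B}$ whose restrictions to $C$ are one and the same embedding $C\to\tilde{C}$.
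\end{lem}
\begin{proof}
For a group $H$, let $W(H)=H^{\Z}\rtimes\Z$ be the unrestricted wreath product. We view $H$ as the subgroup of functions supported at $0$. An inclusion $H\leq H'$ induces an inclusion $W(H)\leq W(H')$.

Let $H^+\leq W(H)$ be generated by the shift and by the functions that are constant on $\Z_{\geq 0}$ and trivial elsewhere. The commutator of such a function with the shift is supported at $0$, and $H\leq[H^+,H^+]$. Moreover, $H^+$ is an extension of a subgroup of $\bigoplus_{\Z}H$ by a subgroup of $H\times\Z$. Hence $A^+$ and $B^+$ are countable amenable groups containing the solvable group $C^+$.

Enumerate $C^+=\{c_k\}_{k\geq 1}$ and $A^+=\{a_k\}_{k\geq 1}$. Define $f\in(C^+)^{\Z}$ and $g\in(A^+)^{\Z}$ by
\begin{align*}
f(4^k)=c_k,\qquad g(2\cdot 4^k)=a_k,\quad\forall k\geq 1,
\end{align*}
with trivial values elsewhere. Let $t$ be the shift, and set
\begin{align*}
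\tilde{C}=\langle t,f\rangle\leq W(C^+),\qquad\tilde{A}=\langle t,f,g\rangle\leq W(A^+).
\end{align*}
The group $\tilde{C}$ is solvable because $W(C^+)$ is.

The supports of $f$ and $g$ are disjoint subsets of $S=\{2^j\ :\ j\geq 0\}$, and two distinct translates of $S$ have at most one point in common. Therefore all the translates of $f$ and $g$ commute modulo $\bigoplus_{\Z}A^+$. Thus $\tilde{A}$ is an extension of a subgroup of $\bigoplus_{\Z}A^+$ by a metabelian group, and it is amenable.

For $k\neq l$, consider the two translates of $g$ that bring $2\cdot 4^k$ and $2\cdot 4^l$ to $0$. Their commutator is supported at $0$, with value $[a_k,a_l]$. Hence $A\leq[A^+,A^+]\leq\tilde{A}$. The same argument with $f$ gives $C\leq\tilde{C}$. We define $\tilde{B}\leq W(B^+)$ in the same way as $\tilde{A}$, using the same $t$ and $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_fg}(a)]
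Apply Lemma \ref{Lem_embed} to the groups of Theorem \ref{Thm_main}. We obtain a non-trivial homomorphism $G\to\tilde{A}\ast_{\tilde{C}}\tilde{B}$, and Theorem \ref{Thm_main}(c) concludes the proof.
\end{proof}

\subsection{Free factors}
In the absence of torsion, we replace finite subgroups by expander graphs. The relations \eqref{square} below are those of a square complex, and the amalgam is modelled on the usual decomposition of VH-complexes as graphs of free groups; see \cite{Wis}.

For a finite field $\F_q$ and $t\in\F_q$, define
\begin{align*}
R_t=\left\{((a,b),(a',b'))\in\F_q^2\times\F_q^2\ :\ aa'+b+b'=t\right\}.
\end{align*}
These sets are pairwise disjoint, and each of them has $q^3$ elements.

\begin{lem}\label{Lem_exp}
Let $(x_i)$ and $(y_j)$ be families in a discrete group, indexed by $\F_q^2$. For every $t\in\F_q$,
\begin{align*}
\Big\|\frac{1}{q^3}\sum_{(i,j)\in R_t}\delta_{x_iy_j}-\frac{1}{q^4}\sum_{i,j}\delta_{x_iy_j}\Big\|_Q\leq\frac{1}{\sqrt{q}}.
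\end{align*}
\end{lem}
\begin{proof}
Let $N$ be the indicator matrix of $R_t$, and let $J$ be the matrix of the same size with all entries equal to $1$. Every row and every column of $N$ has sum $q$. Two distinct rows $(a,b)$ and $(a_1,b_1)$ have inner product $1$ if $a\neq a_1$, and $0$ otherwise. Thus $NN^*=qI+J-E$, where $E$ is the indicator matrix of the relation $a=a_1$, which is positive semidefinite. On the orthogonal complement of the constants, this gives $NN^*\leq qI$. Hence $\|N-q^{-1}J\|\leq\sqrt{q}$. Now apply Lemma \ref{Lem_Q}(b) to $M=q^{-3}(N-q^{-1}J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_fg}(b)]
For $n\geq 7$, let $q=2^n$ and $P_n=\F_q^2$. Let $D_n=R_0$, and let $U_n$ be the union of $64$ of the sets $R_t$ with $t\neq 0$. These are disjoint subsets of $P_n\times P_n$, with
\begin{align*}
|D_n|=2^{3n},\qquad|U_n|=2^{3n+6}.
\end{align*}
Take pairwise disjoint sets $V_n$ ($n\geq 7$) with $|V_n|=2^{3n+3}$, and form a graph by joining every element of $V_n$ to every element of $V_{n+1}$. We call $v\in V_n$ even or odd according to the parity of $n$. For each $v\in V_n$, fix bijections $V_{n+1}\to U_n$ and, if $n\geq 8$, $V_{n-1}\to D_n$. Together they give an injective map $\kappa_v$ from the neighbours of $v$ to $P_n\times P_n$.

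Introduce letters $x_{v,i}$, $y_{v,i}$, $z_{v,i}$ for all $n\geq 7$, $v\in V_n$ and $i\in P_n$. Let $A$ be the free group on the letters $x_{v,i}$, $y_{v,i}$ with $v$ even and $z_{w,i}$ with $w$ odd. Let $B$ be the free group on the remaining letters. Let $e$ be an edge joining an even vertex $v$ to an odd vertex $w$. Write $\kappa_v(w)=(i,j)$ and $\kappa_w(v)=(i',j')$, and define
\begin{align*}
a_e=z_{w,i'}^{-1}\,x_{v,i}\,y_{v,j}\in A,\qquad b_e=x_{w,i'}\,y_{w,j'}\,z_{v,j}^{-1}\in B.
\end{align*}

The first two letters of $a_e$ determine $v$ and $w$, and hence $e$. So do the last two, because $\kappa_v$ is injective. Therefore, in a product $a_e^{-1}a_f$ or $a_ea_f^{-1}$ with $e\neq f$, at most one letter of each factor cancels. In a product $a_ea_f$ or $a_e^{-1}a_f^{-1}$, there is no cancellation. It follows that all the middle letters survive in any reduced word in the $a_e$. Thus the $a_e$ freely generate a subgroup of $A$, and every non-trivial element of this subgroup involves a letter $x$. For the same reasons, the $b_e$ freely generate a subgroup of $B$, all of whose non-trivial elements involve a letter $y$. We identify these two subgroups by $a_e=b_e$, call the result $C$, and set $G=A\ast_C B$.

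With the notation above, let $g_e=z_{w,i'}\,a_e\,z_{v,j}\in G$. Since $a_e=b_e$,
\begin{align}\label{square}
g_e=x_{v,i}\cdot(y_{v,j}z_{v,j})=(z_{w,i'}x_{w,i'})\cdot y_{w,j'}.
\end{align}
We claim that these elements are pairwise distinct. Write $g_e=\alpha_ea_e\beta_e$, where $\alpha_e\in A$ and $\beta_e\in B$ are the two letters $z$. If $g_e=g_f$, then
\begin{align*}
\alpha_f^{-1}\alpha_e=b_f\beta_f\beta_e^{-1}b_e^{-1}\in A\cap B=C.
\end{align*}
The left-hand side involves no letter $x$, so it is trivial. Then $\beta_f\beta_e^{-1}=b_f^{-1}b_e$ is an element of $C$ that involves no letter $y$. Hence $b_e=b_f$ and $e=f$.

Let $\mu_n$ be the average of $\delta_{g_e}$ over the edges between $V_n$ and $V_{n+1}$. By the claim, $\|\mu_n\|_\infty\to 0$. Now fix $n\geq 8$ and $v\in V_n$. Whatever the parity of $v$, \eqref{square} provides families $(X_i)$ and $(Y_j)$ in $G$, indexed by $P_n$ and depending only on $v$, with the following property. If $e$ joins $v$ to $w$ and $\kappa_v(w)=(i,j)$, then $g_e=X_iY_j$. Consequently, $\mu_n-\mu_{n-1}$ is the average over $v\in V_n$ of the elements
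\begin{align*}
\frac{1}{|U_n|}\sum_{(i,j)\in U_n}\delta_{X_iY_j}-\frac{1}{|D_n|}\sum_{(i,j)\in D_n}\delta_{X_iY_j}.
\end{align*}
By Lemma \ref{Lem_exp}, we get
\begin{align*}
\|\mu_n-\mu_{n-1}\|_Q\leq 2\cdot 2^{-n/2}.
\end{align*}
Thus $(\mu_n)$ converges in $Q(G)$, and Lemma \ref{Lem_obstr} shows that $G$ does not have AP.

Finally, embed each of the countable free groups $A$ and $B$ in a free group of rank 2. By the normal form theorem, $G$ is a subgroup of the amalgam of these two groups over $C$, which therefore does not have AP either.
\end{proof}

\section{{\bf A sufficient condition for AP}}\label{Sec_pos}

We now turn to Theorem \ref{Thm_pos}. The proof follows the argument of Bo\.zejko and Picardello \cite{BozPic} for trees, except that each vertex is allowed up to $r$ parents. We say that a kernel $k$ on $G\times G$ has \textit{Schur norm} at most $M$ if $k(x,y)=\langle\xi(y),\eta(x)\rangle$ with $\|\xi\|_\infty\|\eta\|_\infty\leq M$. This norm is submultiplicative for the pointwise product, and $\|\varphi\|_{M_0A(G)}$ is the Schur norm of $(x,y)\mapsto\varphi(x^{-1}y)$.

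\begin{proof}[Proof of Theorem \ref{Thm_pos}]
Let $G=A\ast_C B$. We may assume that $A\neq C\neq B$, since otherwise $G$ is amenable. Let $X$ be the Bass--Serre tree. Its vertices are the cosets $gA$ and $gB$, and two of them are adjacent when they intersect, in which case the intersection is a coset of $C$. Set $\ell(g)=d_X(A,gA)$. For even $N\geq 0$, let $\psi_N$ be the indicator function of $\{\ell=N\}$. Let $\mathcal{J}$ be the weak*-closure in $M_0A(G)$ of the finitely supported functions. We must show that $1\in\mathcal{J}$.

Fix an end of $X$. For $x\in G$, let $xA=v_0(x),v_1(x),\ldots$ be the ray towards this end. Define
\begin{align*}
\Delta_{k,l}(x,y)=\mathbf{1}[v_k(x)=v_l(y)]-\mathbf{1}[v_{k-1}(x)=v_{l-1}(y)],
\end{align*}
where the second term is omitted if $k=0$ or $l=0$. This is the indicator of the pairs whose rays first meet at $v_k(x)=v_l(y)$, and it has Schur norm at most $2$. Since
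\begin{align*}
\psi_N(x^{-1}y)=\sum_{k+l=N}\Delta_{k,l}(x,y),
\end{align*}
we have $\|\psi_N\|_{M_0A(G)}\leq 2(N+1)$. Hence, for $t>0$, the series $e^{-t\ell}=\sum_N e^{-tN}\psi_N$ converges in norm. The functions $e^{-t\ell}$ are positive definite, because the distance on a tree is conditionally negative definite, so they have norm $1$. They converge pointwise to $1$ as $t\to 0$. It therefore suffices to prove that $\psi_N\in\mathcal{J}$ for each even $N$.

Let $K\leq A$ and $K'\leq B$ be finite subgroups as in the statement. Let $Y$ be the graph whose vertices are the cosets $gK$ and $gK'$, where a coset of $K$ and a coset of $K'$ are adjacent when they intersect. The assignment $gK\mapsto gA$, $gK'\mapsto gB$ is a graph morphism $Y\to X$.

Consider a vertex $gK$ of $Y$ and a neighbour $v$ of $gA$ in $X$. The set $gK\cap v$ is either empty or a coset of $K\cap C$, so it meets at most $r$ cosets of $K'$. In other words, $gK$ has at most $r$ neighbours above $v$. The same holds for the vertices $gK'$. Let $P_k(x)$ be the set of endpoints of the paths in $Y$ that start at $xK$ and project onto $v_0(x),\ldots,v_k(x)$. Then $|P_k(x)|\leq r^k$.

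Let $\chi$ be the indicator function of the finite set $K(K'K)^{N/2}$. We have $\chi(x^{-1}y)=1$ exactly when $xK$ and $yK$ are joined by a path of length $N$ in $Y$. If $\ell(x^{-1}y)=N$, such a path must project onto the geodesic from $xA$ to $yA$. Therefore
\begin{align*}
(\chi\psi_N)(x^{-1}y)=\sum_{k+l=N}\Delta_{k,l}(x,y)\,\mathbf{1}[P_k(x)\cap P_l(y)\neq\varnothing].
\end{align*}
By inclusion--exclusion,
\begin{align*}
\mathbf{1}[P_k(x)\cap P_l(y)\neq\varnothing]=\sum_{S\neq\varnothing}(-1)^{|S|+1}\,\mathbf{1}[S\subset P_k(x)]\,\mathbf{1}[S\subset P_l(y)],
\end{align*}
where $S$ runs over the finite sets of vertices of $Y$. For $k,l\leq N$, this kernel has Schur norm at most $2^{r^N}$. We conclude that
\begin{align*}
\|\chi\psi_N\|_{M_0A(G)}\leq 2(N+1)2^{r^N},
\end{align*}
independently of $K$ and $K'$. Every $g$ with $\ell(g)=N$ belongs to $A(BA)^{N/2}$. Hence, as $K$ and $K'$ exhaust $A$ and $B$, the finitely supported functions $\chi\psi_N$ converge pointwise to $\psi_N$. Being bounded in norm, they converge in the weak* topology, and $\psi_N\in\mathcal{J}$.
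\end{proof}

\section{{\bf Questions}}\label{Sec_ques}

Our examples leave the following problems open.

\subsection*{Question 1} Does every amalgam of two amenable groups over $\Z$ have AP?

Over a finite subgroup, the answer is yes by \cite{BozPic}, and over $\bigoplus_{\N}\Z/2\Z$ it is no by Theorem \ref{Thm_main}. To adapt Proposition \ref{Prop_chain}, one would have to replace the measures $p_{H_n}$ by F\o lner averages on $\Z$. We do not know of amenable groups in which the required angles are small.

\subsection*{Question 2} Is there an amalgam of two finitely presented groups with AP, over a finitely generated subgroup, that does not have AP?

Such a group would be finitely presented. The groups in Theorem \ref{Thm_fg}(a) are finitely generated, but our construction gives no control over their presentations.

\subsection*{Question 3} Let $G$ be the fundamental group of a finite graph of finitely generated free groups, with finitely generated edge groups. Does $G$ have AP?

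By Theorem \ref{Thm_fg}(b), a positive answer would have to use the finite generation of the edge groups in an essential way.

\end{document}
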